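\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\na}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sinc}{sinc}

\title{The critical angle for uniqueness of Lions' weak solutions to the 2D inhomogeneous Navier--Stokes equations in bounded domains with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the bounded planar domains with corners in which Lions' weak solutions of the inhomogeneous incompressible Navier--Stokes equations are unique, for initial densities bounded above and away from zero and initial velocities in $L^2_\sigma$. Let $\la<\mu$ be the first two Stokes exponents of a re-entrant corner, and let $\omega_c\approx247.4^\circ$ be the opening at which $\mu=1+(1-\la)^2/2$. If no interior angle exceeds $\omega_c$, weak solutions are unique, and no energy inequality has to be assumed. If one angle exceeds $\omega_c$, there are data arbitrarily close to the rest state for which the unforced problem has two solutions, both satisfying the energy equality. The first result replaces the Lipschitz estimate of the velocity by an estimate in a Riemannian metric that is singular at the corners. The second rests on a cascade of horseshoes accumulating at the vertex.
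\end{abstract}

\section{Introduction}

In a bounded domain $\Om\subset\mathbb R^2$ we consider the system
\begin{equation}\label{ins}
\left\{\begin{aligned}
&\rho_t+\dv(\rho u)=0,\\
&(\rho u)_t+\dv(\rho u\otimes u)-\Delta u+\na P=0,\\
&\dv u=0,
\end{aligned}\right.
\end{equation}
for the density $\rho$, the velocity $u$ and the pressure $P$, with the conditions
\begin{equation}\label{ibc}
(\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0),\qquad u|_{\partial\Om}=0 .
\end{equation}

For constant density, finite-energy solutions are unique in every planar domain, however rough \cite{LP}. For variable density, global weak solutions were constructed by Kazhikhov \cite{Ka}, Simon \cite{Si} and Lions \cite{Li}. For a long time uniqueness was known only for initial velocities better than $L^2$; see \cite{PZZ,DM,Da}. Hao, Shao, Wei and Zhang \cite{HSWZ} reached $u_0\in L^2(\mathbb R^2)$ in the absence of vacuum, by showing that the bound
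\begin{equation}\label{lip}
t^{1/2}\na u\in L^2(0,T;L^\infty)
\end{equation}
is enough for uniqueness. Further results in the plane are due to Crin-Barat, De Nitti, \v Skondri\'c and Violini \cite{CDSV}, \v Skondri\'c \cite{Sk} and Violini \cite{Vi}. Recently Wang \cite{Wa} proved \eqref{lip} in smooth bounded domains, and deduced the uniqueness of vacuum-free weak solutions satisfying the energy inequality. In the opposite direction, there are three-dimensional examples of non-uniqueness that use an external force \cite{ABC}, or densities that are only in $L^p$ with $p$ close to one \cite{XL}.

It is natural to ask whether the theorem of \cite{Wa} holds without smoothness of the boundary, as it does for constant density. At a re-entrant corner $\na u$ behaves like a negative power of the distance to the vertex, so \eqref{lip} is not available. We answer the question completely for domains with corners.

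We first fix the notation. A \emph{domain with corners} is a bounded Lipschitz domain whose boundary is smooth except at finitely many vertices, near each of which it coincides with a sector. Smooth domains and polygons are included. We write $\|\cdot\|_q$ for the $L^q$ norm and $\|\cdot\|=\|\cdot\|_2$. The spaces $L^2_\sigma$ and $H^1_{0,\sigma}$ are the closures of the solenoidal test fields $C^\infty_{0,\sigma}$ in $L^2$ and $H^1$. Further, $\PP$ is the projection onto $L^2_\sigma$, $A$ is the Stokes operator, and $\dot u=u_t+u\cdot\na u$.

Let $\sinc x=x^{-1}\sin x$. For $\pi<\omega<2\pi$ define $\la=\la(\omega)$ and $\mu=\mu(\omega)$ by
\[
\sinc(\la\omega)=-\sinc\omega,\quad 0<\la\omega<\pi;\qquad
\sinc(\mu\omega)=\sinc\omega,\quad \pi<\mu\omega<2\pi,
\]
where $\mu\ne1$ unless $1$ is a double root. By Lemma \ref{exp} below there is exactly one angle $\omega_c$ at which
\begin{equation}\label{crit}
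\mu=1+\tfrac12(1-\la)^2 .
\end{equation}
Numerically $\omega_c\approx247.4^\circ$, with $\la\approx0.593$ and $\mu\approx1.083$.

\begin{definition}\label{def}
Let
\begin{equation}\label{data}
0<\underline\rho\le\rho_0\le\bar\rho,\qquad u_0\in L^2_\sigma .
\end{equation}
A pair $(\rho,u)$ is a global weak solution of \eqref{ins}--\eqref{ibc} if, for every $T>0$, we have $\rho\in L^\infty(\Om\times(0,T))$, $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1_{0,\sigma})$, and
\begin{gather*}
\int\rho_0\varphi(0)\,dx+\iint\rho(\varphi_t+u\cdot\na\varphi)\,dxdt=0,\\
\int\rho_0u_0\cdot g(0)\,dx+\iint\big(\rho u\cdot(g_t+u\cdot\na g)-\na u:\na g\big)\,dxdt=0
\end{gather*}
for all $\varphi,g\in C_0^\infty(\Om\times[0,T))$ with $\dv g=0$.
\end{definition}

Such solutions exist in every bounded Lipschitz domain; see \cite{Si} and \cite[Chapter VI]{BF}. By \cite{DL}, $\rho$ is transported by the measure-preserving flow of $u$. In particular $\underline\rho\le\rho\le\bar\rho$ and $\rho\in C([0,T];L^q)$ for $q<\infty$.

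Our main results are the following.

\begin{theorem}\label{tm1}
Let $\Om$ be a domain with corners whose interior angles are all at most $\omega_c$. For all data satisfying \eqref{data}, problem \eqref{ins}--\eqref{ibc} has exactly one global weak solution. It satisfies the energy equality
\begin{equation}\label{en}
\frac12\int\rho|u|^2(t)\,dx+\int_0^t\|\na u\|^2ds=\frac12\int\rho_0|u_0|^2dx,\qquad t\ge0 .
\end{equation}
\end{theorem}

\begin{theorem}\label{tm2}
Let $\Om$ be a domain with corners that has an interior angle larger than $\omega_c$. For every $\varepsilon_0\in(0,1)$ there are $\rho_0\in C(\overline\Om)$ and $u_0\in L^2_\sigma$ with
\[
\|\rho_0-1\|_\infty+\|u_0\|\le\varepsilon_0
\]
for which \eqref{ins}--\eqref{ibc} has two global weak solutions that differ on every interval $(0,T)$. Both satisfy \eqref{en} and have the regularity \eqref{reg}.
\end{theorem}

\begin{remark}
Without vertices, Theorem \ref{tm1} gives \cite[Theorem 1.2]{Wa}, with the energy inequality as a conclusion instead of a hypothesis. It also covers all convex polygons and re-entrant angles such as $225^\circ$ and $240^\circ$. Theorem \ref{tm2} applies to the L-shaped domain. Thus the Lions--Prodi theorem does not extend to variable density in Lipschitz domains.
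\end{remark}

\begin{remark}
As in \cite[Theorem 1.2]{Wa}, vacuum is excluded. Theorem \ref{tm2} concerns finite-energy data, and we make no claim about smooth data.
\end{remark}

Let us explain where \eqref{crit} comes from. Near the vertex, $u=c_1(t)U_1+c_2(t)U_2+\cdots$, where $U_1$ and $U_2$ are homogeneous of degrees $\la$ and $\mu$. Take as coordinates the stream function $\psi$ of $U_1$ and the travel time $\tau$ along its streamlines, so that $U_1=\partial_\tau$. On a streamline with $\psi$ small, $U_2$ changes $\psi$ while a particle is near the vertex (a kick), and shears in $\tau$ while the particle is near a wall. The product of the two rates is bounded as $\psi\to0$ exactly when $\omega\le\omega_c$. In that case we build a metric in which $u$ has a time-weighted Lipschitz bound (Lemma \ref{metric}). We then compare two solutions through a negative norm of the difference of the densities, as in \cite{HSWZ,Wa}. The regularity of all weak solutions is obtained from the linear momentum equation; compare \cite{Da,Sk}.

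For $\omega>\omega_c$, a flow of very small energy can alternate kicks and shears so as to form a horseshoe of H\'enon type. We place such flows at times $s_n\to0$. The $n$-th horseshoe amplifies a tiny difference between two velocity fields until a small density perturbation is visibly displaced. The inertia of that perturbation creates the difference that the next larger horseshoe amplifies. The picture of an error that climbs from arbitrarily small scales in finite time goes back to Lorenz \cite{Lo}. We obtain the initial density and the two solutions together, from Schauder's theorem.

Section \ref{s2} collects facts about corners. Section \ref{s3} contains the a priori estimates, and Section \ref{s4} constructs the amplifying flow. The two theorems are proved in Section \ref{s5}.

\section{Preliminaries}\label{s2}

Let $\Sigma=\{r>0,\ |\vartheta|<\omega/2\}$ in polar coordinates, $\Sigma_R=\Sigma\cap B(0,R)$, and $\na^\perp=(-\partial_2,\partial_1)$. A function is \emph{clamped} if it vanishes together with its gradient on the two sides of $\Sigma$. A number $z$ with $\operatorname{Re}z>0$ is an \emph{exponent} if there is a nonzero clamped biharmonic function $r^{1+z}f(\vartheta)$. The exponents, with their multiplicities, are the zeros of $(\sin^2z\omega-z^2\sin^2\omega)/(z-1)$; see \cite{KMR,Dau}.

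\begin{lemma}\label{exp}
{\rm(i)} If $\omega<\pi$, all exponents have real part larger than $1$.

{\rm(ii)} If $\omega>\pi$, then $\la_1=\la\in(\frac12,\frac\pi\omega)$ and $\la_2=\mu\in(\frac\pi\omega,\frac{2\pi}\omega)$ are simple exponents, and all others have real part larger than $2\pi/\omega$. The corresponding functions $\psi_i=r^{1+\la_i}f_i(\vartheta)$ can be chosen with $f_1$ even and positive and $f_2$ odd. Moreover $f_i''(\omega/2)\ne0$.

{\rm(iii)} Equation \eqref{crit} has a unique solution $\omega_c$, and $\mu\ge1+\frac12(1-\la)^2$ if and only if $\omega\le\omega_c$. For such $\omega$ one has $\la>0.56$.
\end{lemma}

\begin{proof}
For $0<e<1$ the equation $\sinc^2x=e^2$ has no root with $\operatorname{Re}x\in\pi\mathbb Z$. Letting $e\to0$, we see that it has one root with $0<\operatorname{Re}x<\pi$ and two with $\pi<\operatorname{Re}x<2\pi$. Take $e=|\sinc\omega|$ and $x=z\omega$, and discard $x=\omega$. This locates the exponents, and $\la>1/2$ because $\sinc(\omega/2)>e$.

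The function $f_i''+(1+\la_i)^2f_i$ is a nonzero multiple of $\cos(1-\la)\vartheta$ if $i=1$, and of $\vartheta\sinc((1-\mu)\vartheta)$ if $i=2$. Hence $f_i''(\omega/2)\neq0$. The derivative of $f_1/\cos(1-\la)\vartheta$ vanishes only where $\sin2\la\vartheta+\la\sin2\vartheta$ does. The latter function vanishes at $0$ and $\omega/2$ and has a single critical point between them. So $f_1$ has one sign.

On $(\pi,2\pi)$ the function $\sinc$ decreases up to $\omega_*=4.4934\ldots$ and then increases. Thus $\mu\le1$ for $\omega\ge\omega_*$. On $(\pi,\omega_*]$ both $\la$ and $\mu$ decrease, the latter from $2$ to $1$. So $\mu-1-\frac12(1-\la)^2$ changes sign exactly once. Finally, $\sinc2.55>|\sinc\omega_*|$ gives $\la>2.55/\omega_*>0.56$ on $(\pi,\omega_*]$.
\end{proof}

We put $U_i=\na^\perp\psi_i$. The next lemma is the classical corner theory of \cite{Ko,MP1,MP2}, applied to the stream function.

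\begin{lemma}\label{kon}
{\rm(i)} Let $1<q<\infty$, and suppose that no exponent has real part $2-2/q$. Let $u\in H^1(\Sigma_2)$ be solenoidal, vanish on the sides, and solve $-\Delta u+\na P=f\in L^q(\Sigma_2)$. Then $u=\na^\perp H+u'$ in $\Sigma_1$. Here $H$ is a linear combination of finitely many fixed clamped functions $r^{1+z}(\log r)^lf_{z,l}(\vartheta)$, where $z$ is an exponent with $\operatorname{Re}z<2-2/q$, the $f_{z,l}$ are smooth, and $l=0$ for simple $z$. The coefficients and the norms $\|r^{l-2}\na^lu'\|_{L^q(\Sigma_1)}$, $l\le2$, are at most $C(\|\na u\|_{L^2(\Sigma_2)}+\|f\|_{L^q(\Sigma_2)})$. For $q>2$ the same bound holds for $r^{2/q-1}|\na u'|$.

{\rm(ii)} Let $\omega>\pi$, and denote by $c_i(u)$ the coefficient of $U_i$. If $f\in C_0^\infty(\Sigma)$ and $u$ is the variational solution in $\Sigma$, then $c_i(u)=C_i\int f\cdot\na^\perp(r^{1-\la_i}f_i)\,dx$ with $C_i\ne0$.
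\end{lemma}

Away from the vertices we use the usual interior and boundary estimates for the Stokes system without comment.

\begin{lemma}\label{gn}
In a sector or in any domain with corners, for $u,w\in D(A)$ and $0<\ell\le1$,
\begin{gather}
\|\na u\|_4^2\le C\|\na u\|\|Au\|,\qquad \|u\|_\infty^2\le C\|u\|\|Au\|,\label{gn1}\\
\|\na(u\cdot\na w)\|\le C\big(\|u\|_\infty+\ell^{1/2}\|\na u\|_4\big)\big(\ell^{-1}\|\na w\|+\|Aw\|\big).\label{gn2}
\end{gather}
\end{lemma}

\begin{proof}
Apply Lemma \ref{kon} with $q$ slightly larger than $4/3$, so that $H=0$. Together with the $H^2$ estimates on dyadic annuli, it bounds $\na w$ in $L^4(\Sigma_1)$ and $r^{1/2}\na^2w$ in $L^2(\Sigma_1)$. Rescale, and sum over a covering by balls of radius comparable to $\ell$. With $r$ the distance to the vertices, this gives
\[
\ell^{-1/2}\|\na w\|_4+\|\min(1,r/\ell)^{1/2}\na^2w\|\le C(\ell^{-1}\|\na w\|+\|Aw\|).
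\]
Optimizing in $\ell$ and using $\|u\|_\infty\le C\|u\|^{1/3}\|\na u\|_4^{2/3}$, we get \eqref{gn1}. Since $|u|\le Cr^{1/2}\|\na u\|_4$, we also get \eqref{gn2}.
\end{proof}

Now let $\omega>\pi$. Write $\psi=\psi_1$, $a=\frac{1-\la}{1+\la}$ and $\phi=\frac\omega2-|\vartheta|$, and set
\[
\tau=\psi^aT(\vartheta),\qquad T(\vartheta)=\frac1{1+\la}\int_0^\vartheta f_1^{-2/(1+\la)},\qquad[\tau]=(\tau^2+\psi^{2a})^{1/2}.
\]
Then $U_1\cdot\na\tau=1$. So $(\psi,\tau)\in(0,\infty)\times\mathbb R$ are area-preserving coordinates on $\Sigma$, in which
\begin{equation}\label{ham}
\na^\perp H=H_\psi\partial_\tau-H_\tau\partial_\psi .
\end{equation}
Let $D$ stand for either of $\psi\partial_\psi$ and $[\tau]\partial_\tau$. We write $F=\mathcal O(G)$ if $|D^lF|\le C_lG$ for all $l\ge0$.

\begin{lemma}\label{coord}
{\rm(i)} $\psi\simeq r^{1+\la}\phi^2$, $[\tau]\simeq r^{1-\la}/\phi$, and $|\na\psi|/\psi+|\na\tau|/[\tau]\ls1/(r\phi)$.

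{\rm(ii)} $r^{3-\la}=\psi[\tau]^2B(\vartheta)$, where $B$ is continuous and positive on $[-\frac\omega2,\frac\omega2]$. Moreover $D\vartheta$ and $DB$ are $\mathcal O(\phi)$.

{\rm(iii)} If $H$ is clamped and $|\na^lH|\le C_lr^{1+z-l}$ in $\Sigma_R$ for all $l$, with $z$ real, then $H=\mathcal O(\psi r^{z-\la})$ there.
\end{lemma}

\begin{proof}
Put $e=\frac{3-\la}{1+\la}\in(1,2)$. Since $f_1$ has double zeros at $\pm\omega/2$, near each side $|T|=\phi^{-e}T_1(\phi)+\mathrm{const}$, with $T_1$ smooth and $T_1(0)>0$. This gives (i) and $D\vartheta=\mathcal O(\phi)$. Next, $1/B=f_1^e(1+T^2)$ is a smooth positive function of $(\phi,\phi^e)$, which gives (ii). In (iii), the quotient $H/(\psi r^{z-\la})$ has bounded derivatives of all orders in $(\log r,\vartheta)$, and we apply (ii).
\end{proof}

\section{A priori estimates}\label{s3}

\subsection{Time-weighted energy estimates}

\begin{lemma}\label{lreg}
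In any domain with corners, every weak solution satisfies \eqref{en}, $u(t)\to u_0$ in $L^2$ as $t\to0$, and for all $T$,
\begin{equation}\label{reg}
t^{1/2}(u_t,Au,\dot u),\ t\na\dot u\in L^2(0,T;L^2),\qquad t^{1/2}\na u,\ t\dot u\in L^\infty(0,T;L^2).
\end{equation}
\end{lemma}

\begin{proof}
Keep $(\rho,u)$ fixed, and solve the linear problem
\[
\PP\big(\rho(w_t+u\cdot\na w)\big)+Aw=F
\]
by the Galerkin method in the eigenfunctions of $A$. Testing with $w$ gives the energy identity. Testing with $w_t$ and $Aw$, and using \eqref{gn1}, gives
\[
\frac d{dt}\|\na w\|^2+c(\|w_t\|^2+\|Aw\|^2)\le C\|u\|_4^4\|\na w\|^2+C\|F\|^2,
\]
where $\|u\|_4^4\in L^1(0,T)$. The same estimates hold for the backward adjoint problem with source $F\in L^2(0,T;L^2_\sigma)$ and zero final value. Its solution $g$ is an admissible test function, so $\iint F\cdot u=\int\rho_0u_0\cdot g(0)$. The forward Galerkin solution with datum $u_0$ and no source satisfies the same identity, and hence equals $u$. This proves the assertions with weight $t^{1/2}$. It also gives the energy inequality, hence the strong continuity at $t=0$, and then \eqref{en}.

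Let $w$ be a Galerkin approximation of $u$. Differentiating its equation in time, we find
\[
\frac12\frac d{dt}\int\rho|w_t|^2+\|\na w_t\|^2=-\int\rho u\cdot\na\big((w_t+u\cdot\na w)\cdot w_t\big)-\int\rho(u_t\cdot\na w)\cdot w_t .
\]
Put $N=t\|\na(u,w)\|^2+t^2\|(u_t,w_t,Au,Aw)\|^2$, so that $\int_0^TN\,dt/t\le C$. Lemma \ref{gn} with $\ell\simeq\sqrt t$ gives
\[
t^{1/2}\|u\|_\infty+t^{3/4}\|\na(u,w)\|_4\ls N^{1/4},\qquad t^{3/2}\|\na(u\cdot\na w)\|\ls N^{3/4}.
\]
The right-hand side above is at most a constant times
\begin{multline*}
\|u\|_4\|w_t\|^{1/2}\|\na w_t\|^{3/2}+\|u\|_\infty^2\|\na w\|\|\na w_t\|\\
+\|u\|_\infty\|\na(u\cdot\na w)\|\|w_t\|+\|u_t\|\|\na w\|_4\|w_t\|^{1/2}\|\na w_t\|^{1/2}.
\end{multline*}
By Young's inequality,
\[
\frac d{dt}\Big(t^2\int\rho|w_t|^2\Big)+t^2\|\na w_t\|^2\le C\frac Nt\big(1+t^2\|w_t\|^2\big).
\]
Hence $tu_t\in L^\infty L^2\cap L^2H^1$. The equation and \eqref{gn1} now give $t\|Au\|\le C$, and \eqref{gn2} gives $t\na(u\cdot\na u)\in L^2L^2$.
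\end{proof}

\subsection{The gradient estimate in a singular metric}

In the next statement $r$ is the distance to the re-entrant vertices, with $r=\infty$ if there are none, and $\mathcal L_u$ is the Lie derivative.

\begin{lemma}\label{metric}
Suppose that all angles of $\Om$ are at most $\omega_c$. There are $\gamma\in(0,1)$, $q\in(2,\infty)$, $\ell_0>0$ and Riemannian metrics $\mathsf g_\ell=|\cdot|_\ell^2$ on $\Om$ such that, for $0<\ell\le\ell'\le\ell_0$,
\begin{gather}
C^{-1}|\xi|\le|\xi|_\ell\le C(1+\ell/r)^\gamma|\xi|,\label{m1}\\
|\xi|_{\ell'}\le C(\ell'/\ell)^\gamma|\xi|_\ell .\label{m2}
\end{gather}
If $Au=\PP f$ with $f\in L^q$, then
\begin{equation}\label{m3}
|\mathcal L_u\mathsf g_\ell|_\ell\le CE_\ell,\qquad E_\ell=\ell^{-1}\|\na u\|+\ell^{1-2/q}\|f\|_q .
\end{equation}
If $u$ depends on time and $E_\ell$ is integrable, its trajectories do not reach $\partial\Om$.
\end{lemma}

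\begin{proof}
We work near a re-entrant vertex with $\ell=1$, and define $\mathsf g_\ell$ by scaling. Put
\[
m_0=\tfrac12(1-\la),\qquad d=(3-\la)m_0,\qquad\gamma=1-\la+d .
\]
Then $a(1-m_0)=m_0$. By Lemma \ref{exp}(iii), $\mu\ge\la+d$ and $\gamma<1$. On $\Sigma_2$ define
\[
R=\big(\psi(1+\tau^2)\big)^{1/(3-\la)},\qquad\zeta=\arctan\tau,\qquad \mathsf g=dR^2+R^{2-2d}d\zeta^2 .
\]
By Lemma \ref{coord}, $R^{3-\la}\simeq\psi+r^{3-\la}$, so $r\ls R\ls1$. The Euclidean area element is $(3-\la)R^{2-\la}dR\,d\zeta$.

\emph{Step 1. The coordinates.} Let $K=1+1/[\tau]$. We have
\[
R\partial_R=(3-\la)\psi\partial_\psi,\qquad\partial_\zeta=(1+\tau^2)\partial_\tau-2\tau\psi\partial_\psi .
\]
Thus $\partial_\zeta$ is a combination of the fields $D$ with coefficients $\mathcal O(K(1+|\tau|))$. Moreover $(1+|\tau|)\phi\ls1$ and $(r/R)^{3-\la}=B[\tau]^2/(1+\tau^2)$. So $D\vartheta$ and $D\log(r/R)$ are $\mathcal O((1+|\tau|)^{-1})$, and the position vector satisfies
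\begin{equation}\label{pos}
|(R\partial_R)^i\partial_\zeta^lx|\ls rK^l\quad(l\le1),\qquad|\partial_\zeta^2x|\ls rK^2/\phi .
\end{equation}
We also claim that
\begin{equation}\label{key}
rK\ls R^{1-d},\qquad r^dK^l\ls R^{d(1-l)}\quad(l=0,1,2).
\end{equation}
This is clear for $|\tau|\ge1$. For $|\tau|\le1$ we have $R^{3-\la}\simeq\psi$, $K\simeq1/[\tau]$ and $[\tau]\ge\psi^a$. Hence $rK\ls R^{1-a(1-\la)}\ls R^{1-d}$, and
\[
r^dK^2\simeq\psi^{m_0}[\tau]^{2m_0-2}\le\psi^{m_0-2a(1-m_0)}=\psi^{-m_0}\simeq R^{-d}.
\]
The case $l=1$ is the geometric mean of the cases $l=0$ and $l=2$.

By \eqref{pos} and \eqref{key}, $\mathsf g$ dominates a multiple of the Euclidean metric. Its area element is a constant times $R^{-\gamma}dx$. Therefore $|\xi|\ls|\xi|_{\mathsf g}\ls r^{-\gamma}|\xi|$. We let $\mathsf g_1$ be a smooth convex combination of $\mathsf g$ and the Euclidean metric, equal to the former for $r\le1$ and to the latter for $r\ge2$. This gives \eqref{m1}, where $\gamma$ is the largest of the values at the different vertices.

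\emph{Step 2. Proof of \eqref{m2}.} For $r\ge\ell=1$ use \eqref{m1}. For $r\le1$ put $L=\ell'^{\,1-\la}$ and $Q=L^2\cos^2\zeta+\sin^2\zeta\in[1,L^2]$. Then
\[
\mathsf g_{\ell'}=dR'^2+\ell'^{\,2d}R'^{\,2-2d}d\zeta'^2,\qquad R'=RQ^{1/(3-\la)},\qquad d\zeta'=LQ^{-1}d\zeta .
\]
Since $|\partial_\zeta Q^{1/2}|\le L$, we get $|dR'|\ls L(|dR|+R|d\zeta|)$. Also $\ell'^{\,d}R'^{\,1-d}|d\zeta'|\le\ell'^{\,\gamma}R^{1-d}|d\zeta|$.

\emph{Step 3. Proof of \eqref{m3}.} Take $q$ admissible in Lemma \ref{kon} at all vertices, with $1-2/q\ge\gamma$, and normalize $E_1=1$. For $r\ge1$ we have $|\na u|\ls1$, by Lemmas \ref{exp}(i) and \ref{kon} at the convex corners. Also $|u|\ls1$ for $1\le r\le2$. So it suffices to bound $\mathcal L_u\mathsf g$ on $\Sigma_2$. For a vector field $Y$,
\begin{equation}\label{lie}
|\mathcal L_Y\mathsf g|_{\mathsf g}\ls|\partial_RY^R|+R^{-1}|Y^R|+|\partial_\zeta Y^\zeta|+R^{d-1}|\partial_\zeta Y^R|+R^{1-d}|\partial_RY^\zeta| .
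\end{equation}
For $Y=U_1$ we have $Y^\zeta=\cos^2\zeta$ and $Y^R=R\sin2\zeta/(3-\la)$, so \eqref{lie} is bounded.

By Lemmas \ref{kon} and \ref{coord}(iii), and because $\mu\ge\la+d$,
\[
u=c_1U_1+\na^\perp(H'+H''),\qquad |c_1|\ls1,\qquad H'=\mathcal O(\psi r^d),\qquad|\na^2H''|\ls r^\gamma .
\]
Since $H''$ is clamped, $|\na H''|\ls r^{1+\gamma}\phi$. For $H=H'$ and for $H=H''$ we obtain
\[
|(R\partial_R)^i\partial_\zeta^lH|\ls R^{3-\la}r^dK^l\ls R^{3-\la+d(1-l)},\qquad i+l\le2 .
\]
For $H'$ the first inequality uses $\psi(1+|\tau|)^2\simeq R^{3-\la}$. For $H''$ it uses \eqref{pos} and $2+\gamma=3-\la+d$. The second inequality is \eqref{key}. The field $Y=\na^\perp H$ has components $(Y^R,Y^\zeta)=R^{\la-2}(-H_\zeta,H_R)/(3-\la)$, so each term of \eqref{lie} is bounded.

Finally, $|u\cdot\na R|\ls R$ and $R^{3-\la}\ls r^{1+\la}$, so trajectories stay away from the vertex. Elsewhere $u$ is Lipschitz and vanishes on $\partial\Om$.
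\end{proof}

\section{An amplifying flow near a supercritical corner}\label{s4}

In this section $\omega>\omega_c$, and we work in $\Sigma$ unless $\Om$ is mentioned. Put
\[
m=\frac{\mu-\la}{3-\la},\qquad\beta=\frac{2(1-\la)}{3-\la}.
\]
The assumption $\omega>\omega_c$ is equivalent to $2m<1-\la$. Note that $0<m<\frac14$, $\beta<\frac25$ and $|1-\mu|<\frac12$.

\subsection{The Stokes semigroup in a sector}

\begin{lemma}\label{wt}
There is $\kappa\in(0,\frac14)$ with the following property. Let $W_s=(1+|x|^2/s)^\kappa$ and $W=W_s^{\pm1}$. Uniformly in $s>0$ and $|\arg t|\le\pi/8$,
\begin{gather*}
\|W(tA)^le^{-tA}\PP f\|+|t|^{1/2}\|W\na(tA)^le^{-tA}\PP f\|\le C_l\|Wf\|,\\
|t|^{1/2}\|We^{-tA}\PP\dv F\|\le C\|WF\| .
\end{gather*}
\end{lemma}

\begin{proof}
Let $(z+A)u=\PP f$ with $|\arg z|\le3\pi/4$, and write $u=\na^\perp H$ with $H$ clamped. Poincar\'e's inequality on arcs gives $\|WH/r\|\ls\|Wu\|$ and $\|WH/r^2\|+\|Wu/r\|\ls\|W\na u\|$. Test the equation with $\na^\perp(W^2\bar H)$, after truncating $W$ at infinity. The terms containing derivatives of $W$ are at most $C\kappa(|z|\|Wu\|^2+\|W\na u\|^2+\|Wf\|\|Wu\|)$. For small $\kappa$ we get $|z|\|Wu\|+|z|^{1/2}\|W\na u\|\ls\|Wf\|$. The Cauchy integral for the semigroup gives the first estimate, and duality gives the second.
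\end{proof}

Put $N_t(v)=|t|^{1/2}(\|v(t)\|_\infty+\|\na v(t)\|)$ and $\hat r=\min(1,r/\sqrt t)$, and fix $\mu'\in(\mu,2\pi/\omega)$.

\begin{lemma}\label{sym}
Let $v$ solve the Stokes or the constant-density Navier--Stokes equations in $\Sigma$. Suppose that, at some time $t$, we have $t^iN_t(\partial_t^iv)\le C_iE$ for all $i$, with $E\le1$. Then, for all $i$ and $l$,
\begin{align*}
t^{i+(1+l)/2}|\partial_t^i\na^lv|&\ls E\hat r^{\la-l}&&\text{in }\Sigma,\\
t^{i+(1+l)/2}|\partial_t^i\na^l(v-c_1(v)U_1-c_2(v)U_2)|&\ls E\hat r^{\mu'-l}&&\text{in }\Sigma_{\sqrt t}.
\end{align*}
\end{lemma}

\begin{proof}
Let $t=1$, and regard $\partial_t^iv$ as the solution of a stationary problem. As in Lemma \ref{gn}, $|\partial_t^iv|\ls E\hat r^{1/2}$. Local estimates on balls of radius comparable to $\hat r$ give $|\partial_t^i\na^lv|\ls E\hat r^{1/2-l}$, by induction on $l$ for all $i$ at once. So the stationary forces satisfy $|\na^lf|\ls E\hat r^{-l}$. Lemma \ref{kon} with large $q$ gives the claims for $l=0$, and the local estimates give the rest.
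\end{proof}

The functionals $c_1,c_2$ are continuous on $D(A^2)$. Define $G_i(t)\in L^2_\sigma$ by $\int G_i(t)\cdot f=c_i(e^{-tA}\PP f)$.

\begin{lemma}\label{G}
{\rm(i)} $G_i(t,x)=t^{-1-\la_i/2}G_i(1,x/\sqrt t)$ solves the Stokes equations, and $W_1G_i(1)\in L^2$. Moreover $c_l(G_i(t))=C_it^{-1-\la_i}$ with $C_i>0$ if $l=i$, and $c_l(G_i(t))=0$ otherwise.

{\rm(ii)} The integral $U^*=\int_0^\infty G_1\,dt$ converges absolutely in $C^1_{\rm loc}(\Sigma)$. The function $U^*\cdot\na\psi$ is homogeneous of degree zero and is not identically zero.
\end{lemma}

\begin{proof}
Scaling and the identity $G_i(t+s)=e^{-tA}G_i(s)$ give the first assertion. The weighted bound follows from Lemma \ref{wt} with $W=W_1^{-1}$, because $c_i$ is controlled by local norms. We have $c_i(G_i(t))=\|G_i(t/2)\|^2$, and the mixed coefficients vanish by parity.

Since $r^{1-\la_i}f_i$ is not harmonic, Lemma \ref{kon}(ii) gives $f\in C^\infty_{0,\sigma}$ whose variational solution $u$ has $c_i(u)\neq0$. As $z\downarrow0$, the fields $u_z=(z+A)^{-1}f$ satisfy $\na u_z\to\na u$ in $L^2$ and $Au_z\to f$ in $H^1$. Hence
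\[
\int_0^\infty e^{-zt}\int G_i(t)\cdot f\,dx\,dt=c_i(u_z)\to c_i(u)\neq0 .
\]
So $G_i\ne0$, and $U^*\neq0$ once its convergence is known.

For $f\in C^\infty_{0,\sigma}$ we have $c_1(e^{-tA}f)\to0$ as $t\to0$, and $\|G_1(t)\|=Ct^{-(1+\la)/2}$ is integrable at $0$. So $G_1$, extended by zero to $t<0$, solves the Stokes equations in $\mathbb R\times\Sigma$. Its vorticity is caloric, hence smooth. On compact sets we therefore have $\|G_1(t)\|_{C^1}\ls t^{-(1+\la)/2}$ for $t\le1$, while $\|G_1(t)\|_{C^1}\ls t^{-1-\la}$ for $t\ge1$ by Lemma \ref{sym}.

Thus $U^*=\na^\perp(r^{1-\la}f^*(\vartheta))$, up to a constant in the stream function, is a stationary Stokes flow, and $f^*$ is an entire function. If $U^*\cdot\na\psi\equiv0$, then $f^*$ is a nonzero multiple of $f_1^a$. This is impossible, since $f_1^a$ vanishes to the order $2a\in(0,1)$ at $\omega/2$.
\end{proof}

\subsection{Construction of the background flow}

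\paragraph{Parameters.} Choose successively small numbers $\kappa\gg g\gg b\gg\epsilon>0$, and then integers $j\ge1/\epsilon$ and $k\ge e^{10/\epsilon}$. Constants $c,C$ that occur \emph{in exponents} are positive and depend only on $\omega$. Other constants may depend on all fixed parameters, but not on $n$. Stage $n\ge n_0$ takes place near the time
\[
s=s_n=\exp(-(1+g)^n),\qquad\text{so that }s_{n+1}=s^{1+g}.
\]
Here $n_0$ is large, and $o(1)$ means a quantity that tends to zero as $n_0\to\infty$, uniformly in $n\geq n_0$. We usually omit the index $n$. The \emph{units of stage $n$} are $(t/s,\ x/\sqrt s,\ \sqrt s\,u)$. Put $\delta=s^b$, and define $\alpha,\Lambda,S,\sigma$ by
\[
\Lambda=\alpha\delta^{\la-1},\qquad S=\alpha\delta^{\mu-1}=\Lambda^{-m+1/(4j)},\qquad\sigma=\Lambda^{-m-1/(4j)} .
\]
Then $\alpha^{1+m-1/(4j)}=\delta^{1-\la-2m-(1-\la)/(4j)}$. Since $2m<1-\la$, the amplitude $\alpha$ is small. This is the essential use of $\omega>\omega_c$. We record that
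\begin{equation}\label{par}
\alpha\le\delta^c,\qquad\delta^{-c}\le\Lambda\le\delta^{\la-1},\qquad S\sigma\Lambda^{2m}=1,\qquad S/\sigma=\Lambda^{1/(2j)}\le s^{-\epsilon b}.
\end{equation}
Set
\[
\Gamma_n=(s\delta^2)^\kappa\delta^5s^{(1+\la)/2},\qquad\bar\Gamma=\Gamma_{n+1}s^{-(1+\la)/2},\qquad\gamma_n=\bar\Gamma\delta^{-1-\la}/\sigma .
\]
Both $\bar\Gamma$ and $\gamma_n$ equal $s^{\kappa+O(g)}$. Let $M$ be the largest integer with $\gamma_n(5k)^M\le s^{2\epsilon}$, and let $L=\epsilon\log(1/s)$. Then $M\le L/10$. In the units of stage $n$ we use the times
\[
t_0=s^{g/2},\qquad t_1=\delta^{3/2},\qquad t_2=e^{\lfloor M/4\rfloor},\qquad t_3=\delta^{-8/(1-\la)},
\]
and the variables
\[
y=\log t,\qquad I=\psi/\delta^{1+\la},\qquad\eta=\tau/\delta^{1-\la}.
\]
Primes on functions of $y$ denote derivatives. For $I\simeq1$, Lemma \ref{coord} gives
\begin{equation}\label{geo}
r\simeq\delta\langle\eta\rangle^{1-\beta/2},\qquad r\phi\gtrsim\delta,\qquad|\na I|\ls1/\delta,\qquad|\na\eta|\ls\langle\eta\rangle/\delta .
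\end{equation}
Let $\mathcal S^e$ denote any function with $|\partial_I^i\partial_\eta^l\mathcal S^e|\le C_{il}\langle\eta\rangle^{e-l}$ for $I\simeq1$. Put $\mathbf x(I,\eta)=x/\delta$, and regard $\psi_2(\mathbf x)$ as a function of $(I,\eta)$. By Lemmas \ref{exp} and \ref{coord}, $\mathbf x=\mathcal S^{1-\beta/2}$ and $\psi_2=\mathcal S^{2m}$. Also $\mathbf x_\eta=U_1(\mathbf x)$, and as $\eta\to+\infty$,
\begin{equation}\label{asy}
\partial_I^2\psi_2\sim\kappa_0I^{m-1}\eta^{2m},\qquad|\mathbf x_\eta|^2\sim\kappa_1I^{2/(3-\la)}\eta^{-\beta},\qquad\kappa_0\kappa_1\ne0 .
\end{equation}
These asymptotics may be differentiated.

\paragraph{The model map.} By Lemma \ref{G} there are $\eta_*$ and $\varrho>0$ such that $U^*\cdot\na\psi\ne0$ for $I=1$, $|\eta-\eta_*|\le4\varrho$. Define
\[
K(z)=-\int_{\mathbb R}\partial_\eta\psi_2(1,z+y^{2j})\,dy .
\]
The translates of $K$ span a dense subspace of $C^1[-2\varrho,2\varrho]$. Otherwise $T*K'=0$ for some compactly supported distribution $T\neq0$. But $K'$ is a multiple of a fractional integral of the nonzero function $\partial_\eta^2\psi_2(1,\cdot)\in L^1$, and fractional integration is injective on $L^1$. Hence $T*\partial_\eta^2\psi_2(1,\cdot)=0$, which is impossible because $\hat T$ has isolated zeros.

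We can therefore fix numbers $h_l,\eta_l$, $1\le l\le J$, such that the map
\[
\mathcal M(z_1,z_2)=\Big(z_1+z_2,\ z_2+\sum_lh_lK(\eta_l+z_1+z_2)\Big),
\]
written in the coordinates $Z=(z_1+z_2,z_1)/\varrho$, is within $1/20$ in $C^1([-2,2]^2)$ of
\[
\mathcal B(Z)=(4\sin kZ_1-Z_2,\ Z_1).
\]
Indeed, it suffices to approximate $4\varrho\sin(kz/\varrho)-2z$. In the coordinates $Z$ we use the maximum norm.

Next we choose smooth profiles $\CC_0(y)$ and $h_0(y)$, with derivatives bounded uniformly in $n$. Let $y_l=l/(J+1)$.
\begin{itemize}
\item On $[0,M]$ both profiles are $1$-periodic, with $\CC_0=1$ and $h_0=0$ near the integers. Near $y_l$, $1\le l\le J$, we have $\CC_0=(y-y_l)^{2j}$ and $h_0=h_l$. Elsewhere in $[0,1]$, $\CC_0>0$.
\item The integral $\kappa_0\int_{y_l}^{y_{l+1}}h_0\CC_0^{2m}dy$ equals $1$ for $l=0$, and $0$ for $1\le l\le J$. Outside $[0,M]$, $h_0=0$.
\item $\CC_0=0$ for $y\le-L$, and $\CC_0=1$ on $[-L+1,0]$ and for $y\ge M+1$.
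\item On $[M,M+1]$ we have $1\le\CC_0\le2$ and $\int_M^{M+1}\CC_0'^2\,dy\ge C^*$. The constant $C^*$ depends only on the periodic parts, and is fixed in the proof of Lemma \ref{amp}.
\end{itemize}
Let $\mathcal T$ be the set of zeros of $\CC_0$ in $[0,M]$. For fields that are holomorphic in $|\arg t|<\pi/8$, put
\[
\|v\|_{Y_s}=\sup_t\ (\bar t/s)^{1/2}\Big(\|W_{\bar t}v\|+\bar t^{1/2}\|W_{\bar t}\na v\|+\bar t^{1/2}\|v\|_\infty\Big),\qquad\bar t=s+|t| .
\]

\begin{lemma}\label{back}
There are fields $v_n$, $n\ge n_0$, with $\|v_n\|_{Y_{s_n}}\le\delta_n^c$, such that each $V=\sum_{l\le n}v_l$ solves the constant-density Navier--Stokes equations in $\Sigma$ and has the following property in the units of stage $n$. There is a function $\bar\eta(t)$, equal to $\eta_*$ for $t\le t_1$, such that in the moving coordinates
\[
z_1=\eta-\bar\eta(t),\qquad z_2=(I-1)/\sigma,
\]
and on bounded sets of $z$:

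{\rm(i)} over each interval $i\le y\le i+1$, $0\le i<M$, the flow of $V$ is $\mathcal M+o(1)$ in $C^1$, and its generator is bounded in $L^1_yC^1_z$;

{\rm(ii)} on $0<t\le1$ and on $e^M\le t\le t_3$, the generator is $o(1)$ in $L^1_yC^1_z$.
\end{lemma}

\begin{proof}
\emph{Step 1. Linear control.} We use the units of stage $n$. Let $\nu$ be a large integer. By Lemma \ref{G}, a linear combination $P_i$ of the Stokes flows $\partial_t^lG_i(1+t)$, $\nu\le l\le2\nu$, satisfies
\[
t\,c_i(P_i(t))=\pi_i(y):=C_{\nu,i}\,t^{\nu+1}(1+t)^{-2\nu-1-\la_i},\qquad\int\pi_i\,dy=1,
\]
and its other coefficient vanishes. By Lemma \ref{wt}, $P_i\in Y_1$. For every $y_*>0$ we have $\int_{|y|>y_*}e^{|y|}\pi_i\,dy\to0$ as $\nu\to\infty$. We let $\nu=\nu_n\to\infty$ so slowly that $\|P_i\|_{Y_1}\le s^{-\epsilon}$.

Let $\chi$ be a fixed cutoff with small support that equals one near $0$. For parameters $|p_{y_*,l}|\le1$ put
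\[
\CC_1(y)=\CC_0(y)+\sum_{y_*\in\mathcal T}\sum_{l=0}^{2j-1}p_{y_*,l}\,\chi(y-y_*)\frac{(y-y_*)^l}{l!}.
\]
Superposing parabolic dilates of $P_1$ and $P_2$, we obtain a Stokes flow $v^L$ with
\[
t\,c_1(v^L)=\alpha\,\CC_1'*\pi_1,\qquad t\,c_2(v^L)=\alpha\,h_0*\pi_2,\qquad\|v^L\|_{Y_1}\le\alpha s^{-C\epsilon}.
\]

\emph{Step 2. The nonlinear flow.} Let $\mathcal D(v,\tilde v)=\int_0^te^{-(t-t')A}\PP(v\cdot\na\tilde v+\tilde v\cdot\na v)\,dt'$, integrated along the ray through $t$. For $\tilde s\ge1$ we have
\begin{equation}\label{bil}
\|\mathcal D(v,\tilde v)\|_{Y_1}\le C\|v\|_{Y_1}\|\tilde v\|_{Y_{\tilde s}} .
\end{equation}
Indeed, for fields of norm one and $\bar t=1+|t|$,
\[
\|W_{\bar t}(v\cdot\na\tilde v+\tilde v\cdot\na v)\|\ls\bar t^{-3/2},\qquad\int\|W_{\bar t}\,v\otimes\tilde v\|\,|dt|\ls1 .
\]
Apply Lemma \ref{wt} and \eqref{gn1}, using the second bound when $|t|\ge2$ and $|t'|\le|t|/2$, and the first bound otherwise. On $|t|\le T$, the same argument gains a factor $((1+T)/\tilde s)^{1/4}$.

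Suppose that $V^-=\sum_{l<n}v_l$ has been constructed. By \eqref{bil}, the equation
\[
v_n=v^L-\tfrac12\mathcal D(v_n,v_n)-\mathcal D(v_n,V^-)
\]
has a solution with $\|v_n\|_{Y_1}\le2\alpha s^{-C\epsilon}$ that depends continuously on the parameters. Then $V=V^-+v_n$ solves the Navier--Stokes equations. For $|t|\le2t_3$,
\begin{equation}\label{V}
N_t(V)\le\alpha s^{-C\epsilon}\min(|t|,|t|^{-1})^{1/2},\qquad N_t(V-v^L)\le\alpha\delta^c\min(|t|,|t|^{-1})^{1/2}.
\end{equation}
Cauchy's estimates extend these bounds to time derivatives.

Define $\CC$ and $h$ by $t\,c_1(V)=\alpha\CC'$, $t\,c_2(V)=\alpha h$ and $\CC(\log t_1)=0$. By \eqref{V} and Lemmas \ref{kon} and \ref{sym}, the differences $\CC'-\CC_1'*\pi_1$ and $h-h_0*\pi_2$ are $O(\delta^ce^{-|y|/4})$, and so are their derivatives. Consider the region
\begin{equation}\label{region}
t_1\le t\le t_3,\qquad I\simeq1,\qquad|\eta|\ls1+\Lambda\min(1,s^{-C\epsilon}t^{1/2}).
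\end{equation}
There $r\le\delta^c\sqrt t$ by \eqref{geo}. By \eqref{ham} and Lemmas \ref{sym} and \ref{coord}(iii), the trajectories of $V$ in this region obey
\begin{equation}\label{ode}
\eta'=\Lambda\CC'+S\HH_I,\qquad I'=-S\HH_\eta,\qquad\HH=h(y)\psi_2+\delta^ce^{-|y|/4}\mathcal S^{2m},
\end{equation}
and the $y$-derivatives of the last term have the same form.

\emph{Step 3. Choice of the parameters.} For $t\ge t_1$ let $\bar\eta$ solve the first equation of \eqref{ode} with $I$ frozen at $1$ and $\bar\eta(t_1)=\eta_*$. By \eqref{V} and Gronwall's inequality it stays in the region \eqref{region}, and $\bar\eta=\Lambda(\CC+o(1))$. At each $y_*\in\mathcal T$, with $y_*\equiv y_i$ modulo $1$, we require
\[
\Lambda^{-1}(\bar\eta-\eta_i)=0,\qquad\CC^{(l)}=0\quad(1\le l<2j).
\]
The left-hand sides are continuous in the parameters, and they equal $p_{y_*,0}+o(1)$ and $p_{y_*,l}+o(1)$, uniformly. Brouwer's theorem gives a solution, and all its parameters are $o(1)$.

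With this choice, $\CC-\CC_0$ and $h-h_0$ are $o(1)$, and so is each of their derivatives. Near $y_*$, Taylor's formula gives $\CC-\CC(y_*)=(1+o(1))\CC_0$. Since $S=o(1)$, Gronwall's inequality then gives
\begin{equation}\label{tang}
\bar\eta=\eta_i+(1+o(1))\Lambda(y-y_*)^{2j}+o(1).
\end{equation}
Consequently, for $y\ge-L+1$,
\begin{equation}\label{prof}
\langle\bar\eta\rangle\simeq1+\Lambda\CC_0,\qquad|\CC'|\ls\CC_0^{1-1/(2j)},\qquad|\CC''|\ls\CC_0^{1-1/j}.
\end{equation}

\emph{Step 4. The limit dynamics.} By \eqref{par} and \eqref{ode},
\[
z_1'=S\big[\HH_I(1+\sigma z_2,\bar\eta+z_1)-\HH_I(1,\bar\eta)\big],\qquad z_2'=-\Lambda^{1/(2j)}\HH_\eta(1+\sigma z_2,\bar\eta+z_1).
\]
On $[0,M]$ the first right-hand side is $\kappa_0h_0\CC_0^{2m}z_2+o(1)$ in $C^1_z$, by \eqref{par} and \eqref{asy}. The second is $O(\Lambda^{1/(2j)}(1+\Lambda\CC_0)^{2m-1})$ in $C^1_z$. It is therefore bounded in $L^1$ over each period, and it concentrates on $\mathcal T$. Substitute $y=y_*+\Lambda^{-1/(2j)}\tilde y$, and use \eqref{tang} and dominated convergence. The passage through $y_*$ then tends in $C^1$ to the kick $z_2\mapsto z_2+h_iK(\eta_i+z_1)$. By the choice of $h_0$, the shear before the first kick of a period is $z_1\mapsto z_1+z_2$, and the other shears are trivial. This proves (i).

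Outside $[0,M]$ we have $\int|h|\,dy=o(1)$. For $y\ge-L+1$ we also have $\bar\eta\simeq\Lambda$ there. On $y\le-L+1$ we have $\int|h|\,dy\ls s^\epsilon$, which beats the factor $\Lambda^{1/(2j)}$. This proves (ii) for $t\ge t_1$. For $t\le t_1$ the points considered have $r\simeq\delta$, and by \eqref{V} and Lemma \ref{sym},
\[
\sigma^{-1}\int_0^{t_1}\sup_{r\simeq\delta}\big(|\na V|+\delta^{-1}|V|\big)\,dt\ls\delta^{1/2}/\sigma=o(1).\qedhere
\]
\end{proof}

The sum $v=\sum_{n\ge n_0}v_n$ solves the Navier--Stokes equations in $\Sigma$, and $\|v(0)\|=o(1)$. In the original units, for $0<t\le1$,
\begin{equation}\label{v}
N_t(v)+t^{1/2}\|W_t\na v\|+t\|W_t(v_t,\dot v)\|+t^{3/2}\big(\|\dot v\|_\infty+\|\na\dot v\|\big)\le o(1)\,t^{cb}.
\end{equation}
To see this, note that $v_n$ contributes at most $C\delta_n^c\min(t/s_n,s_n/t)^{1/4}$ to the terms that are linear in $v$. For $\|W_t\partial_tv_n\|$ with $t\le s_n$, we use here that the Duhamel term of $v_n$ is $O(\delta_n^c|t|/s_n)$ in the norm $\|W_{s_n}\cdot\|$. The quadratic terms are controlled by Lemmas \ref{gn} and \ref{sym}.

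\subsection{Propagation of a perturbation to the next stage}

Fix $p=8/(2\la-1)$.

\begin{lemma}\label{sig}
In the units of stage $n$ there is a field $\Phi_n$ on $0<t<t_0$ with the following properties.

{\rm(i)} $|\Phi_n-U_1|\le\delta^cr^\la$ for $r\le\sqrt t$. Moreover $|\na^l(\Phi_n-U_1)|\le C_l\delta^cr^{\la-l}$ for $r\le\sqrt t/2$ and $s^g\le t\le t_0/2$.

{\rm(ii)} Let $f\in L^1(0,t_2;L^2)$ be supported in $\{r\le\sqrt t\}$, and put $E(T)=\int_T^{t_2}\int|f|r^\la dxdt$. Let $w$ solve
\begin{equation}\label{lin}
w_t+Aw+\PP\dv(v\otimes w+w\otimes v)=\PP f,\qquad w(0)=0 .
\end{equation}
Then $w=\Gamma G_1+w_a+w_b$ on $(0,t_2)$, where $\Gamma=\int_0^{t_0}\int f\cdot\Phi_n\,dxdt$ and
\[
\|w_a\|_{L^1L^2}\le s^{cg}E(0)+s^{-\epsilon}E(t_0),\qquad\|w_b\|_{L^1L^p}\le\delta^c\big(|\Gamma|+\|w_a\|_{L^1L^2}\big).
\]
\end{lemma}

\begin{proof}
Fix $\la'\in(\la,\min(\mu,1))$. If $\varphi=e^{-TA}\varphi_0$ with $\|\varphi_0\|\le1$, Lemma \ref{sym} gives
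\begin{equation}\label{ker}
\|r^{-\la'}(\varphi-c_1(\varphi)U_1)\|_\infty+\|\na(\varphi-c_1(\varphi)U_1)\|_{2/(1-\la')}\ls T^{-(1+\la')/2}.
\end{equation}
By Hardy's and the Gagliardo--Nirenberg inequalities,
\[
t^{\frac{1-\la}2}\|r^{\la-1}v_l\|+t^{\frac{1-\la'}2}\|v_l\|_{2/\la'}\ls\mathsf a_l(t):=\delta_l^c\min\Big(\frac{st}{s_l},\frac{s_l}{st}\Big)^{\frac{1-\la'}2}.
\]
Put $\mathsf a=\sum_l\mathsf a_l$ and $F=f-\dv(v\otimes w+w\otimes v)$, and let
\[
\mathsf m=\int f\cdot U_1+\int(v\otimes w+w\otimes v):\na U_1,\qquad\mathsf q=\int|f|r^\la+t^{\frac{\la-1}2}\mathsf a\|w\| .
\]
Then $|\mathsf m|\ls\mathsf q$. By duality, \eqref{ker} gives
\begin{equation}\label{mom}
\|e^{-TA}\PP F(t)-\mathsf m(t)G_1(T)\|\ls T^{-(1+\la)/2}(t/T)^{(\la'-\la)/2}\mathsf q(t).
\end{equation}
Duhamel's formula yields $\int_0^T\|w\|\ls T^{(1-\la)/2}\int_0^T\mathsf q$. Insert this into the definition of $\mathsf q$ on dyadic intervals. Since $\int_0^{t_2}\mathsf a\,dt/t\le\delta^c$, we obtain
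\begin{equation}\label{q}
\int_0^{t_2}\mathsf q\ls E(0),\qquad\int_0^{t_2}t^{\frac{\la-1}2}\mathsf a\|w\|\le\delta^cE(0),\qquad\int_{t_0}^{t_2}t^{\frac{\la-1}2}(\mathsf a-\mathsf a_n)\|w\|\le s^{cg}E(0).
\end{equation}

Let $\Gamma=\int_0^{t_0}\mathsf m\,dt$. We have $\int_0^\infty\|G_1(t-t')\mathbf 1_{t>t'}-G_1(t)\|\,dt\ls t'^{(1-\la)/2}$. So by \eqref{mom} and \eqref{q}, the source $F\mathbf 1_{t<t_0}$ produces $\Gamma G_1$, up to an error $s^{cg}E(0)$ in $L^1L^2$. Let $w_b$ be produced by $-\dv(v_n\otimes w+w\otimes v_n)\mathbf 1_{t>t_0}$. By \eqref{mom} and \eqref{q}, the rest of the source produces a term that satisfies the bound for $w_a$. Finally, $\|e^{-tA}\PP\dv\|_{L^2\to L^q}\ls t^{-1+1/q}$ for $q=2,p$, while $\|v_n\|_\infty\le\delta^c$ and $t_2\le s^{-\epsilon}$. Hence
\[
\|w_b\|_{L^1L^2}+\|w_b\|_{L^1L^p}\le\delta^c\|w\|_{L^1L^2},
\]
and the bound for $w_b$ follows by absorption.

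Define $\Phi_n=U_1+\tilde\Phi$, where
\[
-\tilde\Phi_t+A\tilde\Phi=\PP\big[(\na\Phi_n+\na\Phi_n^{\top})v\big],\qquad\tilde\Phi(t_0)=0 .
\]
Pairing this equation with $w$ gives $\Gamma=\iint f\cdot\Phi_n$. By \eqref{q}, $|\iint f\cdot\tilde\Phi|\le\delta^cE(0)$ for every admissible $f$. This is the first bound in (i).

The source term $(\na U_1+\na U_1^\top)v$ and its derivatives $(t\partial_t)^i$ are $O(t^{(\la-1)/2})$ in $L^2$. The energy estimates for time derivatives therefore give $t^iN_t(\partial_t^i\tilde\Phi)\le C_i$ for $t\le t_0/2$. The proof of Lemma \ref{sym} applies to $\tilde\Phi$, and gives $|\na^l\tilde\Phi|\le C_ls^{-g}r^{\la-l}$ for $r\le\sqrt t$, $s^g\le t\le t_0/2$ and every $l$. Interpolating on dyadic annuli between the first bound and this one, with $l$ large, completes the proof of (i).
\end{proof}

\subsection{Amplification}

From now on $\Om$ is the domain of Theorem \ref{tm2}. After a rigid motion and a dilation, $\Om\cap B(0,4)=\Sigma_4$. Fix a radial cutoff $\chi$ that equals one on $B(0,2)$ and is supported in $B(0,3)$. For $u=\na^\perp H$ with $H$ clamped, put $\check u=\na^\perp(\chi H)$.

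If $u_t-\Delta u+\na P=f$, then $\check u$ solves the same system with force $\chi f+f'$. Here $f'$ is supported in $\{2\le r\le3\}$, and $\|f'\|$ is bounded by the $L^2$ norms of $u_t$, $\na u$ and $f$ on that set; one subtracts from $P$ its mean on that set. By \eqref{v}, $\check v$ thus solves the constant-density Navier--Stokes equations in $\Om\times(0,1)$ with a force $f_0$ that is supported in $\{r\ge2\}$ and satisfies $\|f_0\|\le o(1)t^{\kappa-1}$.

For fields on $\Om\times(0,1)$, with $u(0)=0$, put
\[
\|f\|_{\mathcal F}=\sup_{T\le1}T^{-\kappa}\|t^{1/2}f\|_{L^2(0,T;L^2)},\qquad\|u\|_{\mathcal X}=\|u_t\|_{\mathcal F}+\|Au\|_{\mathcal F}.
\]
Dyadic summation gives $\|f\|_{L^1(0,T;L^2)}\ls T^\kappa\|f\|_{\mathcal F}$. Testing with $u$ and $tu_t$, we see that the Stokes solution operator is bounded from $\mathcal F$ to $\mathcal X$. By \eqref{gn1},
\begin{equation}\label{X}
\|u(T)\|+T^{1/2}\|\na u(T)\|+\|u\|_{L^2(0,T;L^\infty)}\ls T^\kappa\|u\|_{\mathcal X}.
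\end{equation}

We say that $w$ satisfies $(S_n)$ if, in the units of stage $n$, there is $\Gamma\in[\bar\Gamma/2,2\bar\Gamma]$ with
\[
\int_0^{t_2}\inf\Big\{\delta^{-2}\|w_a\|_{L^2(\Sigma_1)}+\|w_b\|_{L^p(\Sigma_1)}:\ w_a+w_b=w(t)-\Gamma G_1(t)\Big\}dt\le\bar\Gamma .
\]
This is a convex condition, and it is closed under convergence in $C([0,1];L^2)$.

Let $u^\pm=\check v+\tilde u^\pm$, and let $X^\pm(t,x)$ be the two flows. For $n>n_0$ define, in the units of stage $n$,
\[
F^\pm(x)=-\int_{t_2}^{t_3}(\Phi\cdot\dot V)(t,X^\pm(t,x))\,dt .
\]
Here $V=\sum_{l\le n}v_l$, and $\Phi$ is $\Phi_{n-1}$, rescaled by the dilation that leaves $U_1$ unchanged. Let $z^\pm(t)$ be the coordinates of $X^\pm(t,x)$ introduced in Lemma \ref{back}.

\begin{lemma}\label{amp}
Let $n>n_0$ and $\|\tilde u^\pm\|_{\mathcal X}\le1$, and suppose that $w=u^+-u^-$ satisfies $(S_n)$. In the units of stage $n$, there is a set of points $x$ of area at least $\delta^3$ on which
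\begin{gather}
|z^\pm(t)|\le C_*\quad(t\le t_3),\qquad|X^+(t,x)-X^-(t,x)|\le s^{2\kappa/3}\quad(t\le t_2),\label{good}\\
|F^+(x)-F^-(x)|\ge\delta^2 .\label{emit}
\end{gather}
The constant $C_*$ is independent of $n$.
\end{lemma}

\begin{proof}
\emph{Step 1. The fields $u^\pm$ are close to $V$.} We work on bounded sets of $z$ and for $t\le t_3$. By \eqref{geo}, such points lie in $\Sigma_1$, at distance at least $c\delta$ from the boundary. The chart $z$ and its inverse have $C^2$ norms at most $\delta^{-C}$. In this region,
\[
t^{1/2}\|\na(v-V)\|_{L^2}\ls\min\big\{(s^g/t)^{1/2},(t/\delta^2)^\kappa\big\},\qquad t^{1/2}|v-V|\ls\min\{1,(s^g/t)^{1/2}\},
\]
and $|\na^2(v-V)|\le\delta^{-C}t^{-3/2}$ by Lemma \ref{sym}. By interpolation and Cauchy's estimates,
\begin{equation}\label{vV}
\int_0^{t_3}\|v-V\|_{C^1}dt\le s^{cg},\qquad|\dot v-\dot V|\le s^{cg}\quad(1\le t\le t_3).
\end{equation}
Interior $H^2$ estimates give $\int_0^{t_3}\|\tilde u^\pm\|_{C^{1-\epsilon}}dt\le s^{\kappa-Cb}$. Since $|z|^{1-\epsilon}\le s^{-\epsilon}(|z|+s)$, the fields $e^\pm=u^\pm-V$, written in the chart, satisfy
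\[
|e^\pm(z)|\le\mathsf e(t),\qquad|e^\pm(z)-e^\pm(\tilde z)|\le\mathsf e(t)(|z-\tilde z|+s),\qquad\int_0^{t_3}\mathsf e\,dt\le s^{cg}.
\]
By Gronwall's inequality, the conclusions of Lemma \ref{back} therefore hold for positions and for finite differences of trajectories of $u^\pm$, with an additive error $s$ in the differences.

\emph{Step 2. Many particles stay in the horseshoe.} Let $\mathcal B_i$ be the flow of $u^-$ over $i\le y\le i+1$, in the coordinates $Z$; for $i=0$ we start at $t=0$. On $[-\frac32,\frac32]^2$ we have
\[
|\mathcal B_i-\mathcal B|\le1/10,\qquad|\mathcal B_i(Z)-\mathcal B_i(\tilde Z)|\le5k|Z-\tilde Z|+s .
\]
Consider the rectangles $\{|kZ_1-\pi l|\le\pi/4,\ |Z_2|\le1\}$ with $|l|\le k/8$. If a path crosses one of them horizontally, its image under $\mathcal B_i$ crosses all of them.

Hence each horizontal segment of $[-1,1]^2$ contains, for every sequence of $M$ rectangles, a point whose orbit visits them in order. A point within $(10k)^{-1}(5k)^{-M}$ of it follows the same sequence, with $\pi/3$ in place of $\pi/4$. These intervals are disjoint, and there are at least $(k/8)^M$ of them. So the particles with $|\cos kZ_1|\ge1/2$ at all $M$ steps fill a set of $Z$-measure at least $c\,40^{-M}\ge cs^\epsilon$. Its area in $x$ is at least $cs^\epsilon\sigma\delta^2\ge2\delta^3$.

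\emph{Step 3. The initial separation.} The equation for $\xi=z^+-z^-$ has the source $(w\cdot\na z)(t,X^+)$. Since $X^+$ preserves area, $(S_n)$ and Chebyshev's inequality give
\[
\int_0^{t_2}\big(\mathbf 1_{\Sigma_1}|w-\Gamma G_1|\big)(t,X^+)\,dt\ls\bar\Gamma\delta^{-4/p}
\]
outside a set of area $\delta^4$, which we discard. We have $|\na z|\ls\Lambda/\delta\le\delta^{\la-2}$. So this part of the source has integral $O(\gamma_n\delta^{2\la-1-4/p})=o(\gamma_n)$.

For $t\ge t_1$ we use $|G_1|\ls t^{-1-\la/2}$, \eqref{geo} and \eqref{region}. The contribution of $\Gamma G_1$ is at most
\[
C\bar\Gamma\delta^{-1}\big(\sigma^{-1}\delta^{-3\la/4}+s^{-C\epsilon}\Lambda\big)=o(\gamma_n),
\]
because $\la>1/2$.

For $t\le t_1$ the particle moves by $o(\delta)$, and $t_1/\delta^2\to\infty$. By Lemma \ref{G}(ii) and scaling, the contribution of $\Gamma G_1$ is $O(\gamma_n)$ in $L^1_t$. Its integral has $z_1$-component $O(\sigma\gamma_n)$ and $z_2$-component $\Gamma\sigma^{-1}\delta^{-1-\la}(U^*\cdot\na\psi+o(1))$. By Lemma \ref{back}(ii) and the choice of $\eta_*$, at $t=1$ we have $|\xi_2|\simeq\gamma_n$ and $\xi_1=o(\gamma_n)$.

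\emph{Step 4. Growth of the separation.} Let $\Xi^i$ be the separation at $y=i$ in the coordinates $Z$. By Step 3, $\Xi^0$ lies in the cone $\{|\Xi_2|\le|\Xi_1|/2\}$. We claim that
\[
|\Xi^{i+1}-D\mathcal B\,\Xi^i|\le|\Xi^i|/5,
\]
where $D\mathcal B$ is evaluated on the orbit of $u^-$. Since $|4k\cos kZ_1|\in[2k-o(1),4k]$, this inequality keeps $\Xi^{i+1}$ in the cone and gives $k|\Xi^i|\le|\Xi^{i+1}|\le5k|\Xi^i|$.

The claim follows by induction from Step 1, provided that the source is $o(|\Xi^i|)$ in $L^1_t$. Up to $t_2$ it is $o(\gamma_n)$, by Step 3. At $t_2$ the separation is $\gamma_n^{3/4}s^{O(\epsilon)}$, and from then on the crude bound $s^{\kappa-Cb}$ of Step 1 suffices. This proves \eqref{good}. We also get $s^{3\epsilon}\le|\Xi^M|\le s^\epsilon$, and
\begin{equation}\label{xi}
|\xi(y)|\ls k^{y-M}|\Xi^M|\quad(0\le y\le M),\qquad\xi(y)=\xi(M)+o(|\Xi^M|)\quad(y\ge M).
\end{equation}
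By the cone condition, $|\xi_2(M)|\simeq|\Xi^M|$.

\emph{Step 5. Proof of \eqref{emit}.} Let $1\le t\le t_3$. Lemmas \ref{sig}(i) and \ref{coord}(iii) give
\[
\delta^{-\la}\Phi=\mathbf x_\eta+\delta^c\mathcal S^{-\beta/2}.
\]
Let $\mathsf D=\partial_y+(\Lambda\CC'+S\HH_I)\partial_\eta-S\HH_\eta\partial_I$. We have $S\langle\eta\rangle^{2m}\ls\Lambda^{m+1/(4j)}$, and $\Lambda|\CC'|/\langle\eta\rangle\ls\Lambda^{1/(2j)}$ by \eqref{prof}. Hence
\[
t^2\dot V/\delta=(\mathsf D^2-\mathsf D)\mathbf x=\Lambda(\CC''-\CC')\mathbf x_\eta+\Lambda^2\CC'^2\mathbf x_{\eta\eta}+\Lambda^{m+1/j}\mathcal S^{-\beta/2}.
\]
By \eqref{prof}, the first two terms are $\Lambda\CC_0^{1-1/j}\mathcal S^{-\beta/2}$. So $\Psi=t^2\delta^{-1-\la}\Phi\cdot\dot V$ satisfies
\[
\Psi=\Lambda(\CC''-\CC')|\mathbf x_\eta|^2+\tfrac12\Lambda^2\CC'^2\partial_\eta|\mathbf x_\eta|^2+\big(\delta^c\Lambda\CC_0^{1-1/j}+\Lambda^{m+1/j}\big)\mathcal S^{-\beta}.
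\]
Put $\Lambda_*=\Lambda^{1-\beta}\sigma$. Since $2m+\beta<9/10$, we have $\Lambda^{m+1/j}=o(\Lambda_*)$. Using \eqref{prof} again, we get $\partial_{z_1}\Psi=o(\Lambda_*)$ and $|\partial_{z_2}\Psi|\ls\Lambda_*$. The last term of $\Psi$ contributes only $o(\Lambda_*)$ to $\partial_{z_2}\Psi$.

Now
\[
F^+-F^-=-\delta^{1+\la}\int_{\log t_2}^{\log t_3}e^{-y}\big(\Psi(z^+)-\Psi(z^-)\big)\,dy .
\]
By \eqref{xi}, the part of the integral outside $[M,M+1]$ is at most $C\Lambda_*e^{-M}|\Xi^M|$, where $C$ does not depend on $C^*$ once $n_0$ is large. By \eqref{asy}, the part over $[M,M+1]$ equals, up to $o(\Lambda_*e^{-M}|\Xi^M|)$, the product of $\frac{2\kappa_1}{3-\la}\Lambda_*\xi_2(M)$ and
\[
\int_M^{M+1}e^{-y}\Big[(\CC_0''-\CC_0')\CC_0^{-\beta}-\frac\beta2\CC_0'^2\CC_0^{-\beta-1}\Big]dy=\frac\beta2\int_M^{M+1}e^{-y}\CC_0'^2\CC_0^{-\beta-1}dy\ge cC^*e^{-M}.
\]
We fix $C^*$ so large that this part dominates. Then $|F^+-F^-|\ge\delta^{1+\la}\Lambda_*s^{4\epsilon}\ge\delta^2$.
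\end{proof}

\section{Proof of the main results}\label{s5}

\subsection{Proof of Theorem \ref{tm1}}

Existence was recalled after Definition \ref{def}, and \eqref{en} is part of Lemma \ref{lreg}. Let $(\rho,u)$ and $(\hat\rho,\hat u)$ be weak solutions with the same data. Put
\[
w=u-\hat u,\qquad\mathcal E=\|w\|_{L^\infty(0,T;L^2)}+\|\na w\|_{L^2(0,T;L^2)}.
\]
By Lemma \ref{lreg} we may subtract the equations and test with $w$. This gives
\begin{equation}\label{rel}
\mathcal E^2\le C\|\na\hat u\|_{L^2(0,T;L^2)}\mathcal E^2+C\int_0^T\Big|\int(\rho-\hat\rho)\,\dot{\hat u}\cdot w\,dx\Big|dt .
\end{equation}
Let $\gamma$ be given by Lemma \ref{metric}. In this subsection $p\in(2,2/\gamma)$ and $1/p+1/p^*=1/2$.

\emph{Step 1. Variation of the flow.} For $0\le\theta\le1$ let $X^\theta$ be the flow of $u^\theta=\hat u+\theta w$, started at a time $t_*>0$. By Lemma \ref{metric} it stays in $\Om$ and is of class $C^1$. The variation $\xi=\partial_\theta X^\theta$ solves $\xi_t=\xi\cdot\na u^\theta+w$ with $\xi(t_*)=0$. By \eqref{m3},
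\[
\frac d{dt}|\xi|_\ell\le CE_\ell|\xi|_\ell+|w(t,X^\theta)|_\ell,\qquad E_\ell=\ell^{-1}\|\na(u,\hat u)\|+\ell^{1-2/q}\|(\dot u,\dot{\hat u})\|_q .
\]
For fixed $N>1$, \eqref{reg} and the Gagliardo--Nirenberg inequality show that $\int_{\ell^2/N}^{\ell^2}E_\ell\,dt\to0$ as $\ell\to0$.

We use the metric $\mathsf g_\ell$ on $[\ell^2/N,\ell^2]$, for $\ell^2=N^{-i}$. If $T$ is small, each such interval, together with the change of metric \eqref{m2}, multiplies lengths by at most $2CN^{\gamma/2}$. We choose $N$ so that this is at most $N^{1/2}$. Since $X^\theta$ preserves area, \eqref{m1} yields
\[
\|\xi(t)\|_p\le CY(t),\qquad Y(t)=\int_0^t(t/s)^{1/2}\big\|(1+\sqrt s/r)^\gamma w(s)\big\|_p\,ds .
\]
Integrate in $\theta$, and let $t_*\to0$, using that $\rho(t_*)-\hat\rho(t_*)\to0$ in $L^1$. We obtain
\begin{equation}\label{dens}
\Big|\int(\rho-\hat\rho)(t)\,\varphi\,dx\Big|\le CY(t)\|\na\varphi\|_{p'}
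\end{equation}
for smooth $\varphi$, and then for all $\varphi\in W^{1,p'}(\Om)$.

\emph{Step 2. Conclusion.} By Hardy's and the Gagliardo--Nirenberg inequalities,
\[
\mathsf w(s):=s^{1/p^*}\|(1+\sqrt s/r)^\gamma w\|_p\ls\sum_e\mathcal E^{1-e}\big(\sqrt s\,\|\na w\|\big)^e,\qquad e\in\Big\{\frac2{p^*},\ \frac2{p^*}+\gamma\Big\}.
\]
The term with exponent $e$ has norm at most $\mathcal E$ in $L^{2/e}(ds/s)$, and $2\le2/e\le p^*$. Since
\[
t^{1/p^*-1}Y(t)=\int_0^t(s/t)^{1/p}\,\mathsf w(s)\,\frac{ds}s,
\]
Young's convolution inequality gives $\|Y/t\|_{L^{p^*}(0,T)}\ls\mathcal E$. By \eqref{dens}, the last term of \eqref{rel} is at most
\[
C\mathcal E\Big(\|t\na\dot{\hat u}\|_{L^2L^2}\|w\|_{L^pL^{p^*}}+\|t\dot{\hat u}\|_{L^pL^{p^*}}\|\na w\|_{L^2L^2}\Big).
\]
We have $L^\infty L^2\cap L^2H^1\subset L^pL^{p^*}$. By \eqref{reg}, the right-hand side of \eqref{rel} is therefore at most $\mathcal E^2/2$ for small $T$. Thus $u=\hat u$ on $[0,T]$, and $\rho=\hat\rho$ by \eqref{dens}. Both solutions are continuous in time with values in $L^2$. So the argument can be restarted at the last time up to which they agree, and they agree for all times. \hfill$\Box$

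\subsection{Proof of Theorem \ref{tm2}}

We use the notation of Section \ref{s4}, with $p=8/(2\la-1)$.

\emph{Step 1. The convex set.} Fix a small $r_0\in(0,1)$. Let $\mathfrak K$ be the set of pairs $(\tilde u^+,\tilde u^-)$ such that $\|\tilde u^\pm\|_{\mathcal X}\le r_0$ and $\tilde u^+-\tilde u^-$ satisfies $(S_n)$ for all $n\ge n_0$. It is convex, and it is compact in $C([0,1];L^2)^2$.

It is also nonempty. Take $\tilde u^-=0$ and $\tilde u^+=\sum_n\Gamma_{n+1}\chi_n(t)\check G_1(t)$. Here, in the units of stage $n$, $\chi_n$ equals one on $[t_0,t_2]$, is supported in $[t_0/2,2t_2]$, and satisfies $t|\chi_n'|\le C$. Then $\|\tilde u^+\|_{\mathcal X}=o(1)$, and on $(0,t_2)\times\Sigma_1$ the difference $\tilde u^+-\bar\Gamma G_1$ has $L^1L^2$ norm at most $s^{cg}\bar\Gamma$.

\emph{Step 2. The initial density.} Given a pair in $\mathfrak K$, put $u^\pm=\check v+\tilde u^\pm$. For $n>n_0$ we work in the units of stage $n$. Let $\chi_n^*(x)\in[0,1]$ be a fixed continuous cutoff of the suprema in \eqref{good}. It equals one where \eqref{good} holds, and vanishes where one of its bounds fails by a factor two. The fields are log-Lipschitz in the interior. So $\chi_n^*$, and $F^\pm$ on its support, depend continuously on $x$ and on the pair. Put
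\[
\theta_n=e_n(s\delta^2)^\kappa\,\chi_n^*\,\max\big\{-1,\min\{1,\delta^{-2}(F^+-F^-)\}\big\}.
\]
By Lemma \ref{amp} there is a unique $e_n\in(0,1]$ such that
\begin{equation}\label{norm}
\int\theta_n(F^+-F^-)\,dx=(s\delta^2)^\kappa\delta^5 .
\end{equation}

In the original units, set $\rho_0=1+\sum_{n>n_0}\theta_n$. The function $\theta_n$ is supported where $r\simeq\delta_n\sqrt{s_n}$. So $\rho_0$ is continuous, $|\rho_0-1|\ls r^{2\kappa}$, and $\|\rho_0-1\|_\infty=o(1)$. Moreover, $\rho_0$ depends continuously on the pair in the uniform norm.

Let $\rho^\pm=1+\theta^\pm$, with $\theta^\pm=\sum_n\theta_n^\pm$, be obtained by transporting $\rho_0$ with $u^\pm$. By \eqref{v} and \eqref{X}, $|X^\pm(t,x)-x|\le t^{1/2+cb}/2$. Hence
\begin{equation}\label{th}
|\theta^\pm(t,x)|\ls(r+\sqrt t)^{2\kappa},
\end{equation}
and $\check v=v$ on the supports of $\theta^\pm$.

\emph{Step 3. The map.} Let $\hat u^\pm$ solve, in $\Om$ and with zero initial value,
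\begin{gather*}
\hat u^\pm_t+A\hat u^\pm+\PP(\check v\cdot\na\hat u^\pm+\hat u^\pm\cdot\na\check v)=\PP(-\theta^\pm\dot v-f_0+Q^\pm),\\
Q^\pm=-\theta^\pm(\tilde u^\pm_t+\check v\cdot\na\tilde u^\pm+\tilde u^\pm\cdot\na\check v)-\rho^\pm\tilde u^\pm\cdot\na\tilde u^\pm .
\end{gather*}
By \eqref{v}, \eqref{X} and \eqref{th}, the terms containing $\check v$ on the left are a small perturbation, and
\[
\|\hat u^\pm\|_{\mathcal X}\le o(1)+Cr_0^2\le r_0 .
\]
The map $(\tilde u^+,\tilde u^-)\mapsto(\hat u^+,\hat u^-)$ is continuous. Indeed, along a convergent sequence in $\mathfrak K$ the densities converge in $C([0,1];L^2)$, by \cite{DL}. So the right-hand sides converge weakly, and compactness and uniqueness for the linear problem give the claim.

\emph{Step 4. The difference $\hat w=\hat u^+-\hat u^-$ satisfies $(S_n)$.} Call stage $l$ \emph{active} after its time $t_2$, and \emph{dormant} before it. While stage $l$ is dormant, we have on $\operatorname{supp}\theta_l$, in the original units,
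\begin{equation}\label{dorm}
|X^+-X^-|\ls t^{(1+\kappa)/2}.
\end{equation}
For $t\ge s_l\delta_l^2$ this follows from the definition of $\chi_l^*$. For smaller $t$ it follows from \eqref{X} and Gronwall's inequality, because $|\na v|\ls t^{-1+cb}$ where $r\gtrsim\sqrt t$.

We now use the units of stage $n$, with $t\le t_2$. Let $w$ solve \eqref{lin} with
\[
f=-\sum_{l\ \rm active}(\theta_l^+-\theta_l^-)\,\dot v .
\]
Only indices $l>n$ occur, and $f$ is supported in $\{r\le\sqrt t\}$. Let $w'$ be the difference between the cutoff of $\hat w$ and $w$. It solves \eqref{lin} with three sources.

The first source is $\chi(Q^+-Q^-)$. By \eqref{th}, $|\theta^\pm|\le s^{\kappa-\epsilon}W_1$. So this source, multiplied by $W_1^{-1}$, is $O(s^{2\kappa-C\epsilon})$ in $L^1L^2$. The second source consists of the terms created by the cutoffs. They are $O(s^{\kappa-C\epsilon})$ in $L^1L^2$ and are supported where $W_1\ge s^{-\kappa}$, so they obey the same weighted bound.

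The third source is $-\Theta\dot v$, where $\Theta=\sum_{l\ \rm dormant}(\theta_l^+-\theta_l^-)$. For $|x-x'|\le h$ we have
\[
|\varphi(x)-\varphi(x')|\ls\mathcal I(x)+\mathcal I(x'),\qquad\mathcal I=|\na\varphi|*\big(|\cdot|^{-1}\mathbf 1_{B(0,2h)}\big).
\]
The flows preserve area, so \eqref{dorm} gives
\[
\Big|\int\Theta\varphi\,dx\Big|\ls s^{3\kappa/2-\epsilon}t^{(1+\kappa)/2}\int W_1|\na\varphi|\,dx .
\]
Thus $\Theta=\dv\mathsf E$ with $|\mathsf E|\ls s^{3\kappa/2-\epsilon}t^{(1+\kappa)/2}W_1$. We write $\Theta\dot v=\dv(\dot v\otimes\mathsf E)-\mathsf E\cdot\na\dot v$ and use \eqref{v}.

Now apply Duhamel's formula and Lemma \ref{wt} with $W=W_1^{-1}$. The terms $v\otimes w'$ are absorbed by \eqref{v}, and we obtain
\begin{equation}\label{born}
\sup_{t\le t_2}\|\hat w-w\|_{L^2(\Sigma_1)}\ls\sup_{t\le t_2}\|W_1^{-1}w'\|\le s^{5\kappa/4}\le s^{g}\bar\Gamma .
\end{equation}

It remains to apply Lemma \ref{sig} to $w$. In the original units, $\|\theta_l\|_1\ls(s_l\delta_l^2)^{1+\kappa}$, and $|\dot v|r^\la\ls t^{(\la-3)/2}$ on the support of $f$. So the contribution of stage $l$ to $\iint|f|r^\la$ after a time $T\ge s_l$ is at most
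\begin{equation}\label{tail}
C\delta_l^{-3}\,\Gamma_l\,(s_l/T)^{(1-\la)/2}.
\end{equation}
Since $\Gamma_{l+1}\le s_l^{g/2}\Gamma_l$, this gives $E(0)\le\delta^{-4}\bar\Gamma$ and $E(t_0)\le s^{cg}\bar\Gamma$.

Next consider $\Gamma=\iint f\cdot\Phi_n$. By \eqref{tail} and Lemma \ref{sig}(i), the stages $l\ge n+2$ contribute $o(\bar\Gamma)$. So does stage $n+1$ after its time $t_3$. Between its times $t_2$ and $t_3$ we may replace $\dot v$ by the field $\dot V$ of that stage, by \eqref{vV}. What remains is exactly $\bar\Gamma$, by \eqref{norm} for $n+1$ and scaling. Hence $\Gamma=(1+o(1))\bar\Gamma$.

Lemma \ref{sig}(ii) now gives $\|w_a\|_{L^1L^2}\le s^{cg}\bar\Gamma$ and $\|w_b\|_{L^1L^p}\le\delta^c\bar\Gamma$. Together with \eqref{born}, this is $(S_n)$ for $\hat w$.

\emph{Step 5. Conclusion.} By Schauder's theorem the map has a fixed point in $\mathfrak K$. At the fixed point,
\[
\PP\big(\rho^\pm(u^\pm_t+u^\pm\cdot\na u^\pm)\big)+Au^\pm=0 .
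\]
So $(\rho^+,u^+)$ and $(\rho^-,u^-)$ are weak solutions on $(0,1)$ with the same data $(\rho_0,\check v(0))$. These data are within $\varepsilon_0$ of $(1,0)$ if $n_0$ is large. By \eqref{emit}, the two flows differ before the time $t_3$ of each stage, and in the original units these times tend to zero. We continue both solutions beyond $t=1$ by the existence theorem. Lemma \ref{lreg} gives \eqref{en} and \eqref{reg}. \hfill$\Box$

\end{document}
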